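\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LLL}{\mathfrak{L}}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\phim}[1]{\phi^{\mathrm{mon}}_{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
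\DeclareMathOperator{\EXP}{EXP}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ncHilb}{ncHilb}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HO}{H}

\title{Microlocal dimensional reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dimensional reduction computes Donaldson--Thomas (DT) invariants of potentials that are linear in some of their variables. We prove a microlocal substitute that needs neither linearity nor a torus action, and use it to determine the local cohomological DT theory of the potentials $x[y,z]+\alpha$. If $\alpha$ is an arbitrary convergent potential of order at least four, then in every dimension the BPS sheaf near the nilpotent locus is the vanishing cycle sheaf of the Abelianization of $\alpha$, a function of three variables. The same holds for a very general multiple of any polynomial $\alpha$ of order three. We deduce a general Hodge-theoretic form of the Cazzaniga--Morrison--Pym--Szendr\H{o}i formula for quantized three-space, a MacMahon formula for punctual Hilbert schemes, and a multiple cover formula for point-like sheaves on Calabi--Yau threefolds.
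\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the cohomological Donaldson--Thomas (DT) theory of noncommutative deformations of affine three-space, including those that lie beyond the reach of dimensional reduction.

\subsection{BPS sheaves of the three loop quiver}
Let $\Msp_n$ be the affine quotient of the space of triples of $n\times n$ matrices by simultaneous conjugation. Its origin is the image of the nilpotent triples. A potential $W$ in noncommuting variables $x,y,z$ defines a function $\Tr W$ near the origin, and a perverse sheaf
\[
\BPS_{W,n}=\varphi_{\Tr W}\IC_{\Msp_n}.
\]
By the integrality theorem of Davison and Meinhardt \cite{DM}, these \emph{BPS sheaves} determine the cohomological DT invariants of $W$. For $n=1$ the BPS sheaf is the vanishing cycle sheaf of the Abelianization $W^{\ab}$ on $\CC^3$. For $n\geq2$ it involves the intersection complex of a singular variety of dimension $2n^2+1$.

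The potential $W_0=x[y,z]$ has Jacobi algebra $\CC[x,y,z]$. Building on \cite{BBS}, Davison showed in \cite[Sec.5]{Dav23} that
\begin{equation}\label{undeformed}
\BPS_{W_0,n}\cong\iota_{*}\QQ_{\CC^3}[3],
\end{equation}
where $\iota$ is the inclusion of the scalar matrices. In particular, the answer does not depend on $n$.

\subsection{Deformed potentials}
Cazzaniga, Morrison, Pym, and Szendr\H{o}i \cite{CMPS} asked how DT invariants change when $W_0$ is deformed. Their computations for cubic deformations suggested that, away from special values of the parameters, the invariants in all dimensions still equal those in dimension one. For an arbitrary deformation $W_t=W_0+t\alpha$ this leads to the following

\begin{question}\label{mainq}
Is $\BPS_{W_t,n}$ isomorphic to $\BPS_{W_t,1}$ near the origin?
\end{question}

Here is some of the evidence on both sides.
\begin{enumerate}[(A)]
\item The motivic invariants are independent of $n$ for $\alpha=zy^2$, and for $\alpha=xyz$ with $t$ very general \cite[Thms.3.1, 3.2]{CMPS}.
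\item Davison and P\u adurariu \cite[Thm.1.5]{DP} gave a positive answer for $\alpha=z^d$, proving a conjecture of \cite{CMPS}. Their deformed dimensional reduction theorem also computes the BPS cohomology for quasihomogeneous $\alpha(y,z)$, under a purity assumption \cite[Cor.7.1]{DP}.
\item For $\alpha=xyz$ the invariants jump when $1+t$ is a root of unity \cite[Thm.3.1]{CMPS}. So some values of $t$ have to be excluded in general.
\item For $\alpha=x^2+y^2+z^2$ the Jacobi algebra is $U(\mathfrak{sl}_2)$. For $n\geq2$ the BPS sheaf leaves the origin and moves to the irreducible representation. So the answer can be negative if $\alpha$ has quadratic terms.
\end{enumerate}

The potentials in (A) and (B) are all linear in one variable, and the proofs depend on this. Our main theorem has no such hypothesis. Its simplest case is the following.

\begin{theorem}\label{ThmFour}
Let $\alpha$ be any convergent potential of order at least four, let $f=\alpha^{\ab}$, and let $W=x[y,z]+\alpha$. For every $n\geq1$ there is a closed embedding of germs $e_n\colon(\CC^3,0)\to(\Msp_n,0)$ and an isomorphism, compatible with monodromy,
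\begin{equation}\label{mainiso}
\BPS_{W,n}\cong e_{n*}\varphi_f\QQ_{\CC^3}[3].
\end{equation}
\end{theorem}

The critical locus of $f$ may have any dimension.

For the general statement, call a potential $\alpha$ \emph{subleading} if it has order at least three and there are positive integer weights for $x,y,z$ making every word of $\alpha$ heavier than $xyz$. Potentials of order at least four are subleading. So are potentials of order three whose cubic part involves only $y$ and $z$: use the weights $(3,4,4)$.

If $W$ is polynomial, then $\BPS_{W,n}$ underlies a monodromic mixed Hodge module, and we write $\mathrm{BPS}^{\nil}_{W,n}$ for its stalk at the origin. For a polynomial $h$ on $\CC^3$ we put
\[
V(h)=(\phim{h}\QQ_{\CC^3})_0\otimes\LLL^{-3/2},
\]
so that $\mathrm{BPS}^{\nil}_{W,1}=V(W^{\ab})$.

\begin{theorem}\label{MainThm}
Let $\alpha$ be a convergent potential of order at least three which is subleading or polynomial, and let $f=\alpha^{\ab}$. For every $n\geq 1$ there is a finite set $E_n\subset\CC^*$, empty if $\alpha$ is subleading, such that for $t\in\CC^*\setminus E_n$ the following hold.
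\begin{enumerate}
\item The conclusion of Theorem \ref{ThmFour} holds for $W=W_t$.
\item If $\alpha$ is polynomial, then $\mathrm{BPS}^{\nil}_{W_t,n}$ and $V(ntf)$ are two fibers of a graded variation of monodromic mixed Hodge structure on a connected curve. In particular, they have the same Hodge numbers.
\item If $\alpha$ is polynomial and subleading, then $\mathrm{BPS}^{\nil}_{W_t,n}\cong V(ntf)$.
\end{enumerate}
\end{theorem}

Thus \emph{every} polynomial potential of order at least three on the three loop quiver has local BPS sheaves independent of $n$, once a very general multiple of $x[y,z]$ is added to it.

\subsection{Microlocal dimensional reduction}
The first step of the proof removes all but three of the variables. Let $\cP$ be a perverse sheaf on a complex analytic space $M$, and let $h$ be a holomorphic function. We call $o\in M$ a \emph{$\cP$-Morse point} of $h$ if, near $o$, the sheaf $\varphi_{h-h(o)}\cP$ is a skyscraper of rank one at $o$.

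\begin{theorem}\label{MDR}
Let $(B,b_0)$ be a germ of a complex manifold, and let $g$ be a holomorphic function near $(o,b_0)\in M\times B$ vanishing at that point. Assume that $o$ is a $\cP$-Morse point of $g(-,b_0)$, with vanishing cohomology $L$. Then there is a holomorphic germ $\sigma\colon(B,b_0)\to(M,o)$ such that, setting $\Phi(b)=g(\sigma(b),b)$, there is an isomorphism near $(o,b_0)$
\[
\varphi_g(\cP\boxtimes\cG)\cong L\otimes(\sigma,\mathrm{id})_*\varphi_\Phi\cG .
\]
It is natural in the constructible complex $\cG$ on $B$, and compatible with monodromy.
\end{theorem}

We call $\Phi$ the \emph{effective potential}. It takes the place of the reduced function in \cite[Thm.1.2]{DP}. Equation \eqref{undeformed} says that the origin is a Morse point, in this sense, of $\Tr W_0$ on the moduli space of \emph{traceless} triples. So $\BPS_{W_t,n}$ is the vanishing cycle sheaf of a function $F_t$ of three variables, with $F_0=f$.

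The function $F_t$ is only defined implicitly, and it depends on $n$. Most of the paper is spent on showing that it is an equisingular deformation of $f$. When $f$ has an isolated critical point, we subtract a small generic linear form and construct an $n$-dimensional simple module near each of the resulting Morse points. These modules account for all critical points of the perturbed $F_t$. Estimates on their traces show that $\partial_tF$ lies in the socle of the Milnor algebra of $F_t$. Nonisolated critical points are then treated by approximation.

\subsection{Consequences for Donaldson--Thomas theory}
Let $\mathcal{Z}^{\nil}_W(T)$ be the DT partition function of the nilpotent representations, with coefficients in the completed Grothendieck ring of monodromic mixed Hodge structures.

\begin{corollary}\label{CorCMPS}
If $\alpha$ is polynomial and subleading, and $W=x[y,z]+\alpha$, then
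\[
\mathcal{Z}^{\nil}_W(T)=\EXP\left(\frac{[V(W^{\ab})]}{\LLL^{1/2}-\LLL^{-1/2}}\cdot\frac{T}{1-T}\right).
\]
For any polynomial $\alpha$ of order at least three, the same identity holds for $W_t$ at the level of Hodge numbers, for all $t$ outside a countable set.
\end{corollary}

If $W$ is quasihomogeneous with positive weights, the nilpotent BPS cohomology is dual to the compactly supported BPS cohomology of \cite{DP}. So for $d\geq3$ we recover the BPS cohomology of $x[y,z]+z^d$ found there. In general our results are local at the origin. They are also sheaf-theoretic, and we make no claim in the Grothendieck ring of varieties.

Next, let $\Hilb^n_W$ be the critical locus of $\Tr W$ on the noncommutative Hilbert scheme, and let $\nu$ be its Behrend function \cite{Beh}. Let $\nu_f$ be the Euler characteristic of the Milnor fiber of $f$ at the origin, minus one. For an isolated critical point this is the Milnor number.

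\begin{corollary}\label{CorMac}
In Theorem \ref{MainThm}, let $t\in\CC^*\setminus\bigcup_nE_n$ and $W=W_t$. Then
\[
\sum_{n\geq0}\chi\big(\Hilb^{n,\nil}_W,\nu\big)\,T^n=\mathrm{M}(-T)^{-\nu_f},\qquad \mathrm{M}(T)=\prod_{d\geq1}(1-T^d)^{-d}.
\]
\end{corollary}

For $\alpha=0$ we have $\nu_f=-1$, and this is the formula of Behrend and Fantechi \cite{BF}. Finally, Theorem \ref{ThmFour} covers every stable sheaf with the same Ext algebra as a point, however obstructed its deformations are.

\begin{corollary}\label{CorCY}
Let $\mathcal{E}$ be a Gieseker stable sheaf on a smooth projective Calabi--Yau threefold, such that $\Ext^*(\mathcal{E},\mathcal{E})\cong\bigwedge^*\CC^3$ as graded algebras. For every $n$, the germ at $\mathcal{E}^{\oplus n}$ of the BPS sheaf of the moduli space of semistable sheaves is isomorphic to its germ at $\mathcal{E}$. In particular, the local BPS invariant at $\mathcal{E}^{\oplus n}$ is the value at $\mathcal{E}$ of the Behrend function of the moduli space of stable sheaves.
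\end{corollary}

\subsection{Related work}
Cohomological dimensional reduction was proved in \cite{Dav17} and globalized by Kinjo \cite{Kin}. Hennecart and Jindal \cite{HJ} use the deformed version of \cite{DP} to describe BPS sheaves of tripled quivers, for deformations that do not involve the added loops. Deformations of $W_0$ in all three variables were studied as algebras by Etingof and Ginzburg \cite{EG}.

Theorem \ref{MDR} is a form of stationary phase, close to the theory of simple sheaves of Kashiwara and Schapira \cite[Ch.VII]{KS}, and it is proved with their methods. The appearance of irreducible $\mathfrak{sl}_2$-modules when $W_0$ is perturbed is familiar in physics \cite{VW,My}. Studying a singularity along its generic polar curve is an idea of L\^e and Teissier, see \cite{Te}, and the residue description of the socle is that of Scheja and Storch \cite{SS}.

\subsection{Conventions and notations}
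A \emph{potential} is a series $\sum c_ww$ in cyclic words in $x,y,z$. All potentials are convergent, meaning that $|c_w|$ grows at most exponentially with the length of $w$. The \emph{order} is the least length that occurs. When the coefficients depend on further variables, we require joint convergence. Convergent noncommutative substitutions can be composed, and those with invertible linear part have convergent inverses.

All functors are derived. We normalize $\varphi_h$ so that it preserves perverse sheaves, and identify it with $\Gamma_{\{\operatorname{Re}h\geq0\}}(-)|_{h=0}$, the monodromy being given by rotating the half-plane \cite[Ch.VIII]{KS}. This makes sense for $\mathbb{R}$-constructible complexes. It commutes with proper direct images, and is supported where $dh$ lies in the singular support. For monodromic mixed Hodge modules, the functor $\phim{h}$ and the twist $\LLL^{1/2}$ we follow \cite[Sec.4]{DP}.

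We write $\Hess$ for the \emph{determinant} of the Hessian matrix, and $\mu(h)\leq\infty$ for the Milnor number at the origin. The condition $\mu(h)\geq k$ depends only on the $k$-jet of $h$, and is Zariski closed \cite[Sec.I.2]{GLS}. Coordinates on $\CC^3$ are denoted $v=(v_1,v_2,v_3)$ or $(x,y,z)$, and $\mm$ is the ideal that they generate. Gradients and Hessians are taken with respect to these coordinates, never the parameters.

\section{Microlocal dimensional reduction}
\subsection{Background and definitions}
Embed $M$ locally in an open set $E\subset\CC^N$, with $o$ as the origin, and extend all functions to $E$. Let $\Lambda=\SSup(\cP)\subset T^*E$. This conic Lagrangian is the support of the characteristic cycle of $\cP$, which is effective. We call $m$ a \emph{$\cP$-critical point} of $h$ if $dh(m)\in\Lambda$. We use two known facts.
\begin{enumerate}[(i)]
\item A point $m$ is $\cP$-critical if and only if it lies in the support of $\varphi_{h-h(m)}\cP$, and $h$ is locally constant on the set of such points \cite[Prop.2.6, Rmk.3.5]{Ma1}.
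\item At an isolated $\cP$-critical point, the dimension of the vanishing cohomology is the intersection multiplicity of the characteristic cycle with the graph of $dh$. This is the index theorem of Ginsburg, L\^e, and Sabbah, see \cite[Thm.2.1]{Ma1}.
\end{enumerate}
So $m$ is $\cP$-Morse if and only if, at $dh(m)$, the characteristic cycle is smooth, of multiplicity one, and transverse to the graph of $dh$.

\begin{lemma}\label{section}
In the situation of Theorem \ref{MDR}, there is a neighborhood of $o$ in which $g(-,b)$ has exactly one $\cP$-critical point $\sigma(b)$, for every $b$ near $b_0$. This point is $\cP$-Morse and depends holomorphically on $b$. Moreover
\begin{equation}\label{variation}
d\Phi(b)=(d_Bg)(\sigma(b),b).
\end{equation}
\end{lemma}
\begin{proof}
The first two statements follow from the implicit function theorem, applied to the transverse intersection of $\Lambda$ with the graph of $d_Eg$. The canonical one-form vanishes on $\Lambda$. Pulling it back along $b\mapsto d_Eg(\sigma(b),b)$ gives $d_Eg\circ d\sigma=0$, which implies \eqref{variation}.
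\end{proof}

\subsection{The reduction isomorphism}
\begin{proof}[Proof of Theorem \ref{MDR}]
Put $g_0=g(-,b_0)$. Choose a Whitney stratification of $M$, adapted to $\cP$, for which $g_0^{-1}(0)$ is a union of strata. Choose a closed ball about $o$, inside the neighborhood of Lemma \ref{section}, whose boundary $S$ is transverse to all strata. Let $\cP'$ be the restriction of $\cP$ to this ball, extended by zero. Then $\SSup(\cP')$ equals $\Lambda$ over the interior, and is contained in $\Lambda+T^*_SE$ over $S$ \cite[Prop.5.4.14]{KS}.

Let $m\in S\cap M$ satisfy $g_0(m)=0$, and let $\tau\in\CC^*$. We claim that $\tau\,dg_0(m)\notin\SSup(\cP')$. Otherwise $\tau\,dg_0(m)=\lambda+\lambda'$, with $\lambda\in\Lambda$ and $\lambda'$ conormal to $S$. Both $dg_0(m)$ and $\lambda$ annihilate the stratum through $m$. Hence so does $\lambda'$, and $\lambda'=0$ by transversality. Then $m$ is $\cP$-critical, which is a contradiction.

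Since $\SSup(\cP')$ is closed and conic and $S$ is compact, we can shrink $B$ so that the claim also holds for every $g(-,b)$, at all points of $S$ where $|g|$ is small. We also arrange that $\sigma(B)$ lies in the interior of the ball. Then, for $|g(m,b)|$ small and $\tau\neq0$,
\begin{equation}\label{onlysigma}
\tau\,d_Eg(m,b)\in\SSup(\cP')\quad\Longrightarrow\quad m=\sigma(b).
\end{equation}

Let $\pi$ be the projection to $B$, and put $K=(\pi,g)_*(\cP'\boxtimes\QQ_B)$. This is a complex on $B\times\CC$, and we denote the last coordinate by $c$. The direct image is proper on the support. By \cite[Prop.5.4.4]{KS}, if $\beta+\tau\,dc\in\SSup(K)$ at $(b,c)$, then there is a point $m$ with
\[
g(m,b)=c,\qquad\tau\,d_Eg(m,b)\in\SSup(\cP'),\qquad\beta+\tau\,d_Bg(m,b)=0.
\]
If $\tau=0$, then $\beta=0$. If $\tau\neq0$ and $c$ is small, then $\beta=-\tau\,d\Phi$, by \eqref{onlysigma} and \eqref{variation}. So near $(b_0,0)$ every covector in $\SSup(K)$ is a multiple of $dc'$, where $c'=c-\Phi(b)$.

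By \cite[Prop.5.4.5]{KS}, in the coordinates $(c',b)$ we therefore have $K\cong K_0\boxtimes\QQ_B$, where $K_0=g_{0*}\cP'$. The complex $K_0$ is locally constant on a punctured disc, and $\varphi_{c'}K_0=L$. Proper direct image, the projection formula, and the Thom--Sebastiani isomorphism \cite{Ma2} now give
\[
\pi_*\varphi_g(\cP'\boxtimes\cG)\cong\varphi_c(K\otimes\cG)\cong\varphi_{c'+\Phi}(K_0\boxtimes\cG)\cong L\otimes\varphi_\Phi\cG .
\]
These isomorphisms are natural in $\cG$ and respect monodromy. Finally, by \eqref{onlysigma}, the complex $\varphi_g(\cP'\boxtimes\cG)$ is supported on the graph of $\sigma$. Near this graph $\cP'=\cP$, and $\pi$ maps the graph isomorphically to $B$.
\end{proof}

\section{The effective potential}
Theorem \ref{MainThm} is trivial for $n=1$, so from now on we fix $n\geq2$. Separating the traces gives $\Msp_n=M\times\CC^3$, where $M$ is the quotient of the space of traceless triples. The second component of a triple $(X_1,X_2,X_3)$ is its \emph{center} $v=(\Tr X_i/n)_i$.

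Let $\cP=\IC_M$, and let $o\in M$ be the origin. The function $\Tr W_0$ does not depend on $v$. So \eqref{undeformed}, which holds for monodromic mixed Hodge modules, says that
\begin{equation}\label{input}
\phim{\Tr W_0}\cP\cong\QQ_o,
\end{equation}
where $\cP$ is twisted to have weight zero.

Call a potential $W$ \emph{regular} if $o$ is a $\cP$-Morse point of $\Tr W|_{M\times\{0\}}$. A regular potential has an effective potential in $\CC\{v\}$, which varies holomorphically in families.

\begin{lemma}\label{basic}
Let $\alpha$ have order at least three.
\begin{enumerate}
\item The set $U$ of $t\in\CC$ for which $W_t$ is regular contains $0$ and has finite complement. For every $t\in\CC$, the point $o$ is $\cP$-critical for $\Tr W_t|_{M\times\{0\}}$.
\item The effective potential of $W_t$ is $ntF_t$, where $F$ is holomorphic near $\{0\}\times U\subset\CC^3\times\CC$. We have $F_0=f$ and $F_t\in\mm^3$.
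\item Adding to $\alpha$ a potential $\gamma$ of order at least $N\geq4$ does not change $F$ modulo $\mm^N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{section}, applied to $\Tr W_t$ with parameters $(v,t)$ near zero, gives germs $\sigma_\alpha(v,t)$ and $\Phi_\alpha(v,t)$. Apply it also to the family
\[
W_0+tc^{-3}\alpha(cx,cy,cz)+tuc^{-N}\gamma(cx,cy,cz),
\]
which is holomorphic in $(t,c,u)$ near zero. This gives $\sigma(v,t,c,u)$ and $\Phi(v,t,c,u)$. Scaling the matrices by $c\neq0$ is an automorphism of $(M,\cP)$. By uniqueness of the critical point, we obtain identities of germs in $(v,t,c)$:
\begin{gather*}
\sigma_\alpha(cv,t)=c\cdot\sigma(v,t,c,0),\\
\Phi_\alpha(cv,t)=c^3\Phi(v,t,c,0),\qquad\Phi_{\alpha+\gamma}(cv,t)=c^3\Phi(v,t,c,c^{N-3}).
\end{gather*}
Setting $c=0$ in the first identity gives $\sigma_\alpha(0,t)=o$, so $U$ contains a neighborhood of $0$. The $2$-jet of $\Tr W_t$ at $o$ is affine linear in $t$, and $\Lambda$ is algebraic. So $U$ is constructible, and therefore cofinite. Being $\cP$-critical is a closed condition, which finishes (1).

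Comparing powers of $c$ in the other two identities gives $\Phi_\alpha\in\mm^3$ and $\Phi_{\alpha+\gamma}-\Phi_\alpha\in\mm^N$. These relations extend from small $t$ by analytic continuation. Since $\sigma_\alpha(v,0)=o$, we have $\Phi_\alpha(v,0)=0$, and $\partial_t\Phi_\alpha(v,0)=nf(v)$ by \eqref{variation}. This proves (2) and (3).
\end{proof}

Our information about $F$ will come from simple modules, through the next lemma.

\begin{lemma}\label{link}
Let $(\rho,t)\in\Msp_n\times\CC^*$ be sufficiently close to $(0,0)$, and let $\ell$ be a linear form in $x,y,z$. Assume that $\rho$ is simple, and is a nondegenerate critical point of $\Tr(W_t-t\ell)$ on $\Msp_n$. Then the center $v$ of $\rho$ is a nondegenerate critical point of $F_t-\ell$, and
\[
\Tr(W_t-t\ell)(\rho)=nt\,(F_t-\ell)(v).
\]
\end{lemma}
\begin{proof}
Write $\rho=(m,v)$. Since $\rho$ is simple, $M$ is smooth at $m$. So $\cP$-critical and $\cP$-Morse points near $m$ are critical and nondegenerate critical points in the usual sense. The function $\Tr\ell=n\ell(v)$ does not depend on $m$. Hence $m=\sigma_\alpha(v,t)$, and the Hessian along $M$ is nondegenerate. The restriction of $\Tr(W_t-t\ell)$ to the graph of $\sigma_\alpha(-,t)$ is $nt(F_t-\ell)$. It is critical at $v$, and its Hessian matrix is a Schur complement in the nondegenerate Hessian matrix at $\rho$.
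\end{proof}

Now let $\alpha$ be subleading, and fix weights that show this. The \emph{excess} of a word is its weight minus the weight of $xyz$. Let $S_N$ be the finite-dimensional space spanned by the monomials $x^iy^jz^k$ of degree at least three and excess between $1$ and $N$. We regard its elements both as polynomials and as potentials. We write $h_{\leq N}$ for the part of a series $h$ of excess at most $N$.

\begin{lemma}\label{triangular}
If $\alpha$ is subleading, then $U=\CC$, and all monomials of $F_t$ have positive excess. Write $F^\gamma$ for the function attached to $\alpha+\gamma$. Then
\[
\Psi\colon S_N\to S_N,\qquad f_{\leq N}+\gamma\longmapsto(F^\gamma_1)_{\leq N}
\]
is an automorphism of algebraic varieties.
\end{lemma}
\begin{proof}
Let $\alpha_c$ be obtained from $\alpha$ by multiplying each word of excess $j$ by $c^j$. Consider $W_0+\alpha_c+\gamma$ for $(c,\gamma)\in\CC\times S_N$. By Lemma \ref{basic}(1) the point $o$ is always $\cP$-critical. So by Lemma \ref{section} this potential is regular for small $(c,\gamma)$.

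Weighted scaling of the matrices by $u\in\CC^*$ transforms the potential with parameters $(c,\gamma)$ into a constant multiple of the one with parameters $(uc,\gamma_u)$. So it is regular for all $(c,\gamma)$. Applying this to the multiples of $\alpha$ gives $U=\CC$.

The same scaling shows that the part of excess $j$ of the effective potential is an entire function of $(c,\gamma)$ which is homogeneous of weight $j$. Here $c$ has weight one, and the part $\gamma^{(i)}$ of $\gamma$ of excess $i$ has weight $i$. This function vanishes at $(0,0)$, so it is zero for $j\leq0$. For $1\leq j\leq N$ it is a polynomial, whose linear term is given by \eqref{variation}. It therefore equals $n\gamma^{(j)}$ plus a polynomial in $c,\gamma^{(1)},\dots,\gamma^{(j-1)}$. Setting $c=1$ shows that $\Psi$ is unitriangular.
\end{proof}

\section{Simple modules near Morse points}
In this section $\alpha$ has order at least three and $\mu=\mu(f)$ is finite. We identify $\xi\in\CC^3$ with the linear form $\sum\xi_iv_i$.

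\subsection{Rescaling a Morse point}
Let $s$ be a parameter. We consider two \emph{moves} on germs $g\in\mm^2\subset\CC\{s,v\}$.
\begin{enumerate}
\item[(C)] A change of the coordinates $v$, holomorphic in $s$, which fixes $v=0$.
\item[(R)] A rescaling $g\mapsto g(r_1v_1,r_2v_2,r_3v_3)/r_1r_2r_3$. Here the $r_i$ are powers of $s$, each dividing the product of the other two. The move is allowed only if the result is holomorphic.
\end{enumerate}
The \emph{volume} $\Delta$ of a sequence of moves is the product of its factors $r_1r_2r_3$. Up to a unit, the sequence divides $\Hess g|_{v=0}$ by $\Delta$. We say that $g$ is \emph{Morse} if $\Hess g|_{v=0}$ is a unit of $\CC\{s\}$.

\begin{lemma}\label{boxes}
For $\xi$ in a dense subset of $\CC^3$, there are an integer $e\geq1$ and $\mu$ holomorphic arcs $p(s)$ through the origin which, for $s\neq0$, are distinct nondegenerate critical points of $f-s^e\xi$, and which have the following property. For each arc, the germ
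\begin{equation}\label{startgerm}
(f-s^e\xi)(p+v)-(f-s^e\xi)(p)
\end{equation}
is made Morse by a sequence of moves whose volume is divisible by $s^{e+1}$. The first move is the rescaling by $(\varepsilon,\varepsilon,\varepsilon)$, where $\varepsilon$ is the largest power of $s$ dividing $p$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a power of $s$. Say that a germ $g\in\mm^2$, in any number of variables, is \emph{$\lambda$-invertible} if there is a holomorphic germ $\psi(s,\eta)$ with
\[
\psi(s,0)=0,\qquad\nabla g(\psi(s,\eta))=\lambda\eta,\qquad\psi'(0,0)\neq0 .
\]
Here $\psi'$ is the Jacobian matrix with respect to $\eta$. A change of coordinates multiplies $\nabla g$ by an invertible matrix, which can be absorbed by a change of the coordinates $\eta$. So (C) preserves $\lambda$-invertibility. Differentiating, we see that along $\psi$ the Hessian matrix $g''$ satisfies
\begin{equation}\label{inverse}
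g''\cdot\psi'=\lambda\cdot\mathrm{Id}.
\end{equation}

\emph{Step 1: the arcs.} The germ $\nabla f$ is finite of degree $\mu$. Choose $\xi$ outside the tangent cone of its discriminant. Then $u(\xi+\eta)$ is a regular value for all small $u\neq0$ and all small $\eta\in\CC^3$. After substituting $u=s^e$ for a suitable $e$, the covering becomes trivial. Its sheets are bounded, so they extend over $s=0$. We obtain $\mu$ holomorphic germs $p(s,\eta)$ with
\[
\nabla f(p(s,\eta))=s^e(\xi+\eta),\qquad p(0,\eta)=0.
\]
Write each of them as $\varepsilon\bar p(s,\eta)$, with $\varepsilon=s^k$ and $k\geq1$ maximal. After moving $\xi$ slightly, $\bar p(0,0)\neq0$ for all of them. The arcs are $p(s)=p(s,0)$.

Fix one arc. Since $f\in\mm^3$, we may rescale \eqref{startgerm} by $(\varepsilon,\varepsilon,\varepsilon)$. The result $g$ is $\lambda$-invertible, with $\lambda=s^e/\varepsilon^2$ and $\psi=\bar p(s,\eta)-\bar p(s,0)$. Only the condition $\psi'(0,0)\neq0$ needs proof. For small $\theta\in\CC$ we have $p(s,\theta\xi)=p((1+\theta)^{1/e}s,0)$. So $\bar p(0,\theta\xi)=(1+\theta)^{k/e}\bar p(0,0)$, which has nonzero derivative at $\theta=0$.

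\emph{Step 2: splitting off a square.} Let $a_0$ be the largest power of $s$ dividing the matrix $g''|_{v=0}$. By \eqref{inverse}, $b=\lambda/a_0$ is holomorphic. Rescale by $(a_0,a_0,a_0)$. The new germ is $b$-invertible, by means of $\psi(s,a_0\eta)/a_0$, and its Hessian matrix at $s=v=0$ is nonzero. If $b=1$ it is Morse, and we stop.

Otherwise, the splitting lemma with parameters gives a move (C) that brings it to the form $x^2+h(s,y,z)$. Now the first component of $\psi$ is $b\eta_1/2$, which vanishes at $s=0$. The other two components do not depend on $\eta_1$, because $\nabla h$ is locally invertible for $s\neq0$. So $h$ is $b$-invertible.

\emph{Step 3: the remaining two variables.} From now on $\psi$ refers to $h$. Since $\psi'(0,0)\neq0$, the restriction of $\psi$ to some line is an immersion. Change the coordinates $(y,z)$ so that its image is the $z$-axis. Then $b$ divides $\nabla h$ along this axis. Writing $h=\sum c_{ij}y^iz^j$, this means that
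\begin{equation}\label{lowi}
b\mid c_{ij}\qquad\text{for }i\leq1.
\end{equation}
Let $a$ be the largest power of $s$ dividing the matrix $h''|_{y=z=0}$. Then $a\mid b$, by \eqref{inverse}. We claim that
\begin{equation}\label{cubic}
a\mid c_{20},\qquad a\mid c_{21},\qquad a^2\mid b\,c_{30}.
\end{equation}

Put $H=\Hess h=h_{yy}h_{zz}-h_{yz}^2$. By \eqref{lowi}, $ab$ divides $H(0)$. By \eqref{inverse}, the matrix
\[
\psi'|_{\eta=0}=\frac{b}{H(0)}\begin{pmatrix}h_{zz}&-h_{yz}\\-h_{yz}&h_{yy}\end{pmatrix}(0)
\]
is holomorphic, so $H(0)$ divides $ab$. Thus $H(0)$ is $ab$ times a unit. Moreover $(H\circ\psi)\det\psi'=b^2$, so $H\circ\psi$ is a power of $s$ times a unit of $\CC\{s,\eta\}$. Hence
\begin{equation}\label{constH}
ab\mid H\circ\psi .
\end{equation}

If $a=b$, then $\det\psi'$ is a unit, so $b$ divides $\nabla h$ and \eqref{cubic} is clear. Assume that $a\neq b$. In the rest of this paragraph, all derivatives are evaluated at $y=z=0$. Since $b^2\mid h_{yz}^2$, the product $h_{yy}h_{zz}$ is $ab$ times a unit, and so $h_{zz}$ is $b$ times a unit. We have
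\begin{align*}
H_z&=h_{yyz}h_{zz}+h_{yy}h_{zzz}-2h_{yz}h_{yzz},\\
H_y&=h_{yyy}h_{zz}+h_{yy}h_{yzz}-2h_{yz}h_{yyz}.
\end{align*}
The $z$-axis factors through $\psi$, so $ab\mid H_z$ by \eqref{constH}. By \eqref{lowi}, the last two terms of $H_z$ are divisible by $ab$. Therefore $a\mid h_{yyz}$. Next, the derivative of \eqref{constH} along the first coordinate of $\eta$ shows that $a^2b$ divides $h_{zz}H_y-h_{yz}H_z$. It divides the second term, so $a^2\mid H_y$. The last two terms of $H_y$ are divisible by $ab$, hence by $a^2$. Therefore $a^2\mid b\,h_{yyy}$, which proves \eqref{cubic}.

\emph{Step 4: the last rescaling.} Replace $s$ by $s^2$, for all arcs at once, so that $a$ and $b$ have square roots. Rescale $x^2+h$ by
\[
(r_1,r_2,r_3)=\big((ab)^{1/2},b^{1/2},a^{1/2}\big).
\]
Each $r_i$ divides the product of the other two, and $r_1r_2r_3=ab$. The move is allowed if $ab$ divides $c_{ij}b^{i/2}a^{j/2}$ whenever $i+j\geq2$. For $i\leq1$ this follows from \eqref{lowi} and $a\mid b$. For $i\geq2$ and $i+j\geq4$ it follows from $a\mid b$ alone. The three remaining cases follow from \eqref{cubic}. The result is Morse, since $H(0)/ab$ is a unit.

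Whether we stopped in Step 2 or here, the volume is divisible by $\varepsilon^3a_0b=\varepsilon s^e$.
\end{proof}

\subsection{Lifting the moves to potentials}
The divisibility condition in (R) is what makes the following construction possible.

\begin{proposition}\label{spheres}
Let $p$ be one of the arcs of Lemma \ref{boxes}, and let $\Delta$ be the volume of its sequence of moves. There is a germ $q\in\varepsilon\,\CC\{s,t\}^3$ with $q(s,0)=p(s)$ such that
\begin{enumerate}
\item $\nabla F_t(q)=s^e\xi$;
\item $(\Hess F_t)(q)$ is $\Delta$ times a unit of $\CC\{s,t\}$;
\item $(\partial_tF)(q,t)$ is divisible by $\Delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider potentials $\omega+t\beta$, where $\omega$ and $\beta$ have coefficients in $\CC\{s\}$ and satisfy the following conditions: $\omega^{\ab}=0$; the cubic part of $\omega$ is a unit times $W_0$; and $\beta$ has order at least two. The first condition forces $\omega$ to have order at least three.

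As a cyclic potential, $W_0$ is invariant under translation of the variables by scalars. So after translating by $p$ and dropping the constant term, $W_0+t(\alpha-s^e\xi)$ has the above form, with $\beta^{\ab}$ equal to \eqref{startgerm}.

Every move on $\beta^{\ab}$ lifts to a transformation of $\omega+t\beta$ that preserves these conditions. For (C), order the monomials of the coordinate change in any way, and substitute. This multiplies the cubic part of $\omega$ by the determinant of the linear part.

For (R), rescale the variables and divide by $r_1r_2r_3$. We must check that the coefficients remain holomorphic. If there is only one cyclic word of multidegree $(i,j,k)$, then its coefficients in $\omega$ and $\beta$ are those of the Abelianizations, and there is nothing to prove. Otherwise, either $i,j,k\geq1$, or two of $i,j,k$ are at least $2$. In both cases $r_1r_2r_3$ divides $r_1^ir_2^jr_3^k$.

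Let $\omega+t\beta$ be the potential obtained after all the moves. On triples of matrices $Y$ consider the function
\[
G(Y,s,t)=t^{-3}\Tr(\omega+t\beta)(tY).
\]
It is holomorphic for $Y$ in any bounded set and $(s,t)$ small. At $s=t=0$ it is $\Tr(uW_0+Q)$, with $u\neq0$ and $Q$ a nondegenerate quadratic form. After diagonalizing $Q$, one sees that the critical points of this function are the $n$-dimensional representations of $\mathfrak{sl}_2$.

Let $Y_0$ be the irreducible one. The kernel of the Hessian at $Y_0$ is the space of $1$-cocycles of $\mathfrak{sl}_2$ with values in $\mathfrak{gl}_n$. By Whitehead's lemma this is the tangent space to the conjugation orbit. So $Y_0$ is a nondegenerate critical point on $\Msp_n$. By the implicit function theorem on a slice, it extends to a holomorphic family $Y(s,t)$ of simple nondegenerate critical points of $G(-,s,t)$.

Now apply the substitutions to $tY(s,t)$, to return to the original variables. We obtain a holomorphic family of triples
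\[
\rho(s,t)=p(s)\cdot\mathrm{Id}+\varepsilon t\,\rho_1(s,t).
\]
For small nonzero $s$ and $t$, each substitution is an equivariant local isomorphism at the relevant point. It preserves simplicity, since its inverse is also a noncommutative series. So $\rho(s,t)$ is a simple nondegenerate critical point of $\Tr(W_t-ts^e\xi)$, with critical value
\[
nt\,(f-s^e\xi)(p)+\Delta\,t^3\,G(Y(s,t),s,t).
\]

Let $q$ be the center of $\rho$. Lemma \ref{link} gives (1), together with
\[
(F_t-s^e\xi)(q)=(f-s^e\xi)(p)+\Delta\,t^2\,G(Y(s,t),s,t)/n .
\]
Differentiating this with respect to $t$ and using (1) gives (3).

Finally, $(\Hess F_t)(q)$ has no zeros with $s\neq0$. This follows from Lemma \ref{link} if $t\neq0$, and from the nondegeneracy of $p$ if $t=0$. So it is a power of $s$ times a unit. At $t=0$ it equals $(\Hess f)(p)$, which is $\Delta$ times a unit. This proves (2).
\end{proof}

\section{Equisingularity of the effective potential}
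Throughout this section $\alpha$ has order at least three. Let $J$ be the ideal generated by the components of $\nabla F$. Write
\[
\nabla F=A\cdot v,\qquad A=\int_0^1F_t''(uv)\,du,\qquad D=\det A .
\]
By Lemma \ref{basic}(2), the entries of $A$ lie in $\mm$.

We say that $F$ is \emph{equisingular} at $t_0\in U$ if either $\mu(F_t)$ is finite and constant near $t_0$, or $\partial_tF\in\mm J$ in $\CC\{v,t-t_0\}$.

\subsection{Isolated critical points}
We recall the properties of the Grothendieck residue that we need; see \cite{SS} and \cite[Ch.5]{GH}. Let $h=(h_1,h_2,h_3)$ be a deformation of a finite map germ of degree $\mu$. The quotient by the $h_i$ is a free module of rank $\mu$ over the ring of parameters. It carries a linear form $\Res$, compatible with specialization, for which the pairing $\Res(a_1a_2)$ is perfect. At parameters for which the zeros $q$ of $h$ are simple, $\Res(a)=\sum_qa(q)/\det h'(q)$. If the origin is the only zero and $h=A\cdot v$, then $\Res(a\det A)=a(0)$.

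\begin{proposition}\label{socle}
Assume that $\mu=\mu(f)$ is finite. Then $\mu(F_t)=\mu$ for small $t$, and there is a germ $\kappa\in\CC\{t\}$ such that, in $\CC\{v,t\}$,
\begin{equation}\label{congr}
\partial_tF\equiv\kappa D,\qquad\Hess F\equiv\mu D\qquad\pmod{\mm J}.
\end{equation}
\end{proposition}
\begin{proof}
Apply the above to $h=\nabla F-s^e\xi$, with parameters $(s,t)$. Proposition \ref{spheres} gives $\mu$ generically distinct zeros $q_1,\dots,q_\mu$, so these are all the zeros. The characteristic polynomial of multiplication by $v_j$ on the quotient is therefore $\prod_i(X-v_j(q_i))$. At $s=0$ it is $X^\mu$, because $q_i(0,t)=0$. So all $\mu$ zeros of $\nabla F_t$ lie at the origin, and $\mu(F_t)=\mu$.

By Proposition \ref{spheres}, the ratios $\kappa_i=(\partial_tF/\Hess F)(q_i,t)$ are holomorphic in $(s,t)$. For $a\in\CC\{v,t\}$ we have
\[
\Res(a\,\partial_tF)=\sum_ia(q_i,t)\,\kappa_i,\qquad\Res(a\Hess F)=\sum_ia(q_i,t).
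\]
Set $s=0$, and put $\kappa(t)=\sum_i\kappa_i(0,t)$. The two right hand sides become $\kappa\,a(0,t)$ and $\mu\,a(0,t)$, while $\Res(aD)=a(0,t)$. Since the pairing is perfect, \eqref{congr} holds modulo $J$.

To improve $J$ to $\mm J$, let $q$ be one of the $q_i$. The values of $\partial_tF$ and $\Hess F$ at $q$ are divisible by $\Delta$, hence by $s^{e+1}$. So is the value of $D$. Indeed, we have
\[
D(q)\,q=s^e\operatorname{adj}(A(q))\,\xi,
\]
where the adjugate is divisible by $\varepsilon^2$, and some component of $q$ is $\varepsilon$ times a unit.

Now write either $\partial_tF-\kappa D$ or $\Hess F-\mu D$ as $\sum_ja_j\,\partial F/\partial v_j$. Its value at $q$ is $s^e\sum_ja_j(q,t)\xi_j$. Since this is divisible by $s^{e+1}$, we get $\sum_ja_j(0,t)\xi_j=0$. This holds for a dense set of $\xi$, so $a_j\in\mm$.
\end{proof}

For subleading potentials we can pass from small $t$ to all $t$.

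\begin{proposition}\label{allt}
If $\alpha$ is subleading, then $\mu(F_t)=\mu(f)$ for every $t\in\CC$. If $\mu=\mu(f)$ is finite, then $\kappa$ is entire, and the congruences \eqref{congr} hold modulo $\mm J+\mm^{\mu+1}$ near every $t_0\in\CC$.
\end{proposition}
\begin{proof}
We first show that $\mu(F_1)\geq\mu(f)$ for every subleading potential. Suppose that $\mu(f)$ is finite. The condition $\mu(F_t)\geq\mu(f)$ defines a closed analytic subset of $\CC$. By Proposition \ref{socle} it contains a neighborhood of $0$, so it is all of $\CC$.

Suppose that $\mu(f)=\infty$. By Sard's theorem, adding a general form of degree $N$ to $f$ makes its critical point isolated. Lift this form to a potential, and add it to $\alpha$. We obtain potentials $\alpha_N$, subleading for large $N$, such that
\begin{equation}\label{approx}
\alpha_N-\alpha\text{ has order }N,\qquad\mu_N:=\mu(\alpha_N^{\ab})<\infty,\qquad\mu_N\to\infty .
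\end{equation}
The finite case and Lemma \ref{basic}(3) now give $\mu(F_1)=\infty$.

For the opposite inequality, fix $k$. Take $N$ so large that all monomials of excess greater than $N$ have degree greater than $k$. Let $\Sigma\subset S_N$ be the Zariski closed subset on which $\mu\geq k$. The inequality just proved, applied to all the potentials $\alpha+\gamma$, shows that the automorphism $\Psi$ of Lemma \ref{triangular} satisfies $\Psi(\Sigma)\subset\Sigma$. The descending chain of closed sets $\Psi^j(\Sigma)$ stabilizes, so $\Psi(\Sigma)=\Sigma$. Hence $\mu(F_1)\geq k$ implies $\mu(f)\geq k$. Thus $\mu(F_1)=\mu(f)$, and replacing $\alpha$ by $t\alpha$ gives the first statement.

Let $\mu$ be finite. The quotient by $\mm J+\mm^{\mu+1}$ is a coherent sheaf on the $t$-line. The Jacobian ideal of each $F_t$ contains $\mm^\mu$, has colength $\mu$, and is minimally generated by three elements. So all fibers of this sheaf have dimension $\mu+3$, and it is a vector bundle. The section $D$ vanishes nowhere, since its residue is $1$. The relations \eqref{congr} therefore extend to all of $\CC$ by analytic continuation.
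\end{proof}

\subsection{Nonisolated critical points}
In this case the deformation $F_t$ is analytically trivial.

\begin{proposition}\label{noniso}
Assume that $\mu(f)=\infty$. Then $\partial_tF\in\mm J$ in $\CC\{v,t-t_0\}$ for $t_0=0$. If $\alpha$ is subleading, this holds for every $t_0\in\CC$.
\end{proposition}
\begin{proof}
Choose potentials $\alpha_N$ as in \eqref{approx}, and fix $k$. By Lemma \ref{basic}(3), for large $N$ the ideal $\mathfrak{a}=\mm J+\mm^k$ is the same for $\alpha_N$ as for $\alpha$. So are the classes of $\partial_tF$, $\Hess F$ and $D$ modulo $\mathfrak{a}$. Applying Proposition \ref{socle} or Proposition \ref{allt} to $\alpha_N$, we find that
\[
\partial_tF\equiv\kappa_ND,\qquad\Hess F\equiv\mu_ND\qquad\pmod{\mathfrak{a}}
\]
for all large $N$. The integers $\mu_N$ take more than one value, so the second congruence forces $D\in\mathfrak{a}$. The first then gives $\partial_tF\in\mathfrak{a}$. Since $k$ is arbitrary, the result follows from Krull's intersection theorem.
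\end{proof}

\subsection{The main theorem}
\begin{proof}[Proof of Theorems \ref{ThmFour} and \ref{MainThm}]
The first theorem is a special case of the second.

We begin by finding a cofinite set $U'\subset U$, containing $0$, on which $F$ is equisingular. If $\alpha$ is subleading we take $U'=\CC$, by Propositions \ref{allt} and \ref{noniso}.

If $\alpha$ is polynomial, consider the scheme of triples $(m,v,t)$ for which $d_E\Tr W_t(m,v)\in\Lambda$. By transversality it is \'etale over $\CC^3\times\CC$ along the curve $\{o\}\times\{0\}\times U$. So $F$ is a regular function on a Zariski neighborhood $Z$ of this curve which is \'etale over $\CC^3\times\CC$. In particular, the jets of $F_t$ at the origin are regular functions on $U$.

If $\mu(f)$ is finite, the condition $\mu(F_t)=\mu(f)$ is then constructible. It holds near $0$ by Proposition \ref{socle}, hence on a cofinite set. If $\mu(f)=\infty$, the relation $\partial_tF\in\mm J$ of Proposition \ref{noniso} holds in the algebraic local ring of $Z$, by faithful flatness. Hence it holds at all but finitely many points of the curve. This defines $U'$, and we put $E_n=\CC\setminus U'$.

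Equisingularity has the following consequences:
\begin{enumerate}[(a)]
\item the germs $\varphi_{F_t}\QQ_{\CC^3}$ at the origin, for $t\in U'$, are isomorphic with their monodromy, up to automorphisms of $(\CC^3,0)$;
\item along $\{0\}\times U'$, the complex $\varphi_F\QQ_{\CC^3\times\CC}$ has locally constant cohomology, and its formation commutes with restriction to a fixed value of $t$.
\end{enumerate}
Since $U'$ is connected, both can be checked locally in $t$. If the Milnor number is finite and constant, the origin is the only critical point of $F_t$ in a fixed Milnor ball, and the Milnor fibrations form a locally trivial family; see \cite{LR}. If instead $\partial_tF=\sum a_j\,\partial F/\partial v_j$ with $a_j\in\mm$, then the vector field $\partial_t-\sum a_j\,\partial/\partial v_j$ annihilates $F$ and is tangent to the $t$-axis. Its flow trivializes the family.

For nonzero $t\in U'$, Theorem \ref{MDR} gives
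\[
\BPS_{W_t,n}=\varphi_{\Tr W_t}(\cP\boxtimes\QQ_{\CC^3}[3])\cong L_t\otimes(\sigma,\mathrm{id})_*\varphi_{ntF_t}\QQ_{\CC^3}[3].
\]
The same theorem, with the $t$-line as $B$, shows that the monodromy of the line $L_t$ is locally constant on $U$. So it is trivial, by \eqref{input}. Multiplying a function by a nonzero constant does not change the isomorphism class of its vanishing cycle sheaf. Part (1) now follows from (a).

Finally, let $\alpha$ be polynomial, and fix a nonzero $t_0\in U'$. On $M\times Z$ consider the regular function
\[
g=\Tr W_t+(t_0-t)\,nF_t(v).
\]
Its effective potential is $nt_0F_t(v)$. Let $\mathcal{H}$ be the restriction of $\phim{g}(\cP\boxtimes\QQ_Z)\otimes\LLL^{-3/2}$ to the curve $\{o\}\times\{0\}\times U'$. For $t\in U'$ let $Z_t\subset Z$ be the fiber over $t$, and let $g_t$ be the restriction of $g$ to $M\times Z_t$. The morphism $\QQ_Z\to\QQ_{Z_t}$ induces a morphism of complexes of monodromic mixed Hodge structures
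\[
\mathcal{H}_t\longrightarrow\big(\phim{g_t}(\cP\boxtimes\QQ_{Z_t})\big)_{(o,0)}\otimes\LLL^{-3/2}.
\]
By Theorem \ref{MDR}, its naturality in $\cG$, and (b), this morphism is an isomorphism, and $\mathcal{H}$ has locally constant cohomology. Both assertions can be checked on the underlying constructible complexes.

We have $g_{t_0}=\Tr W_{t_0}$, so $\mathcal{H}_{t_0}\cong\mathrm{BPS}^{\nil}_{W_{t_0},n}$. The function $g_0=\Tr W_0+nt_0f(v)$ is the sum of a function on $M$ and a function on $\CC^3$. So $\mathcal{H}_0\cong V(nt_0f)$, by \eqref{input} and the Thom--Sebastiani theorem for monodromic mixed Hodge modules \cite[Sec.2]{DM}. This proves (2).

If $\alpha$ is also subleading, then $U'=\CC$ is contractible. The restriction $\HO(\CC,\mathcal{H})\to\mathcal{H}_t$ is then an isomorphism of monodromic mixed Hodge structures for every $t$. This proves (3).
\end{proof}

\section{Applications}
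\subsection{The Cazzaniga--Morrison--Pym--Szendr\H{o}i formula}
Let $\mathfrak{M}_n^{\nil}$ be the nilpotent locus in the stack $\mathfrak{M}_n$ of triples of $n\times n$ matrices. By definition,
\[
\mathcal{Z}^{\nil}_W(T)=\sum_{n\geq0}\big[\HO_c(\mathfrak{M}_n^{\nil},\phim{\Tr W}\QQ_{\mathfrak{M}_n})\otimes\LLL^{-n^2}\big]\,T^n .
\]

\begin{proof}[Proof of Corollary \ref{CorCMPS}]
Taking stalks at the origin in the cohomological integrality theorem \cite[Thm.A]{DM}, in the form recalled in \cite[Sec.4.3]{DP}, gives
\[
\mathcal{Z}^{\nil}_W(T)=\EXP\Bigg(\sum_{n\geq1}\frac{[\mathrm{BPS}^{\nil}_{W,n}]}{\LLL^{1/2}-\LLL^{-1/2}}\,T^n\Bigg).
\]
By Theorem \ref{MainThm}, it remains to check that $[V(ch)]=[V(h)]$ for $c\in\CC^*$. A monodromic mixed Hodge structure is a variation on $\CC^*$, and $V(ch)$ is obtained from $V(h)$ by a dilation of $\CC^*$. A pure polarizable variation on $\CC^*$ becomes constant on a finite cyclic cover, so its isomorphism class is invariant under dilations. Apply this to the graded pieces of the weight filtration.
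\end{proof}

\subsection{Punctual Hilbert schemes}
The noncommutative Hilbert scheme $\ncHilb_n$ parametrizes triples of $n\times n$ matrices together with a cyclic vector. It is smooth of dimension $2n^2+n$, and the map $\pi_n\colon\ncHilb_n\to\Msp_n$ is proper. The locus $\Hilb^{n,\nil}_W$ is the fiber of $\Hilb^n_W$ over the origin.

\begin{proof}[Proof of Corollary \ref{CorMac}]
By \cite{MR} and \cite[Sec.4]{DM}, there is an isomorphism
\[
\bigoplus_{n\geq0}\pi_{n*}\QQ_{\ncHilb_n}[2n^2]\cong\Sym\Bigg(\bigoplus_{d\geq1}\IC_{\Msp_d}[-1]\otimes\HO(\mathbb{P}^{d-1},\QQ)\Bigg),
\]
where $\Sym$ is formed using the direct sum of representations. The functor $\varphi_{\Tr W}$ commutes with $\pi_{n*}$ and with $\Sym$; see \cite[Prop.3.11]{DM}, and \cite[Sec.2]{DavF} for convergent potentials. Apply it, and take Euler characteristics of stalks at the origin.

The Behrend function is the pointwise Euler characteristic of $\varphi_{\Tr W}\QQ[2n^2+n]$ \cite{Beh}. By Theorem \ref{MainThm}, the stalk of $\BPS_{W,d}$ at the origin has Euler characteristic $\nu_f$. Therefore
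\[
\sum_{n\geq0}\chi\big(\Hilb^{n,\nil}_W,\nu\big)(-T)^n=\prod_{d\geq1}(1-T^d)^{d\nu_f}.\qedhere
\]
\end{proof}

\subsection{Point-like sheaves}
\begin{proof}[Proof of Corollary \ref{CorCY}]
By Toda \cite[Thm.1.1, Cor.1.2]{To1}, over an analytic neighborhood of $\mathcal{E}^{\oplus n}$ in the coarse moduli space, the stack of semistable sheaves is the critical locus of $\Tr W$ on the $n$-dimensional representations of the Ext quiver of $\mathcal{E}$. Here $W$ is the convergent potential of a minimal cyclic $A_\infty$-structure on $\Ext^*(\mathcal{E},\mathcal{E})$. In these charts the BPS sheaf is $\BPS_{W,n}$; see \cite{To2}.

In our case the Ext quiver has one vertex and three loops, and $W$ has order at least three. Its cubic term is the triple Yoneda product on $\Ext^1(\mathcal{E},\mathcal{E})$, followed by the trace. By hypothesis this form is alternating and nonzero. So after rescaling a variable, $W=x[y,z]+\alpha$ with $\alpha$ of order at least four, and Theorem \ref{ThmFour} applies.
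\end{proof}

\end{document}
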